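\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\bP{\mathbb P}
\def\Gm{\mathbb G_m}
\def\cO{\mathcal O}
\def\cU{\mathcal U}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\cL{\mathcal L}
\def\cM{\mathcal M}
\def\M{\overline M}
\def\SM{\overline{\mathcal M}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{The Hassett--Keel program in genus four over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

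\subjclass[2020]{Primary 14L24, 14H10; Secondary 14D23, 14E30}
\keywords{moduli, log canonical model, genus four, mixed characteristic}

\begin{abstract}
We show that for every $\alpha\in(8/17,1]$, the log canonical model $\M_4(\alpha)$ exists over $\Spec\Z$ and is the moduli space of an explicit class of curves, and that the critical values of $\alpha$ are the same in all characteristics. In particular, the Hyeon--Lee contraction of Weierstrass genus two tails is defined over $\Z$. To prove this, we realize all the models with $8/17<\alpha<7/10$ in a single variation of GIT, which couples the Chow point of a bicanonical curve with the multiplication of its differentials.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we run the log minimal model program for the moduli space of stable curves of genus four over $\Spec\Z$, from beginning to end. Let $\SM_4$ be the moduli stack over $\Z$, with canonical class $K=13\lambda-2\delta$. For rational $\alpha$, put
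\[
R(\alpha)=\bigoplus_{m\ge0,\ m\alpha\in\Z}\Gamma\big(\SM_4,m(K+\alpha\delta)\big),\qquad \M_4(\alpha)=\Proj R(\alpha).
\]
In characteristic zero, Hassett and Hyeon \cite{HH1,HH2} constructed a divisorial contraction at $\alpha=9/11$ and a flip at $\alpha=7/10$, which produces the moduli space $\M_4^{hs}$ of h-stable curves. Hyeon and Lee \cite[Theorem~1.1]{HL} then proved that $\M_4(\alpha)\simeq\M_4^{hs}$ for $2/3<\alpha<7/10$, and that there is a morphism $\Xi:\M_4^{hs}\to\M_4(2/3)$ contracting the Weierstrass genus two tails. We extend their theorem to every $\alpha$ and every characteristic, including mixed characteristic.

\begin{theorem}\label{T:main}
Let $8/17<\alpha\le1$.
\begin{enumerate}
\item The $\alpha$-semistable curves of Definition~\ref{D:ss} form an algebraic stack $\SM_4(\alpha)$, smooth and of finite type over $\Z$. The ring $R(\alpha)$ is finitely generated, and $\M_4(\alpha)$ is the adequate moduli space of $\SM_4(\alpha)$. The same holds over any field $k$, and the log canonical model over $k$ maps to $\M_4(\alpha)\otimes k$ by a finite universal homeomorphism.
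\item In every characteristic, $\SM_4(\alpha)$ changes precisely at
\[
\alpha_c=\tfrac9{11},\ \tfrac7{10},\ \tfrac23,\ \tfrac{19}{29},\ \tfrac59,\ \tfrac{23}{44},\ \tfrac12,\ \tfrac{29}{60}.
\]
There are open immersions $\SM_4(\alpha_c\pm\epsilon)\subset\SM_4(\alpha_c)$, inducing projective birational morphisms
\[
\M_4(\alpha_c+\epsilon)\longrightarrow\M_4(\alpha_c)\longleftarrow\M_4(\alpha_c-\epsilon).
\]
The program ends with $\M_4(8/17)=\Spec\Z$, and the models below $8/17$ are empty.
\item Let $\overline J$ be the normalized closure of the locus of pairs
\[
\big(\text{Chow point of the bicanonical curve }C,\ \ \Sym^2H^0(\omega_C)\to H^0(\omega_C^{2})\big).
\]
The models $\M_4(\alpha)$ with $8/17<\alpha<7/10$ are the quotients $\overline J/\!\!/(SL_4\times SL_9)$ for the polarizations $\cO(a,b)$, $a,b>0$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{C:Xi}
Over $\Z$ and over every field, $\M_4(\alpha)$ is the moduli space $\M_4^{hs}$ of h-stable curves for $2/3<\alpha<7/10$. There is a birational morphism $\Xi:\M_4^{hs}\to\M_4(2/3)$ whose exceptional locus is the locus of Weierstrass genus two tails.
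\end{corollary}

Adequate moduli spaces \cite{Alp} replace good moduli spaces outside characteristic zero. We do not claim that the homeomorphism in (1) is an isomorphism for every $k$.

In characteristic zero, modular interpretations of all the models $\M_4(\alpha)$, and the list in (2), are known. Alper, Fedorchuk, Smyth and van der Wyck \cite{AFSvdW,AFS17} treat $\alpha>2/3-\epsilon$ in all genera. Fedorchuk \cite{Fed} and Casalaina-Martin, Jensen and Laza \cite{CMJL12,CMJL14} treat $\alpha\le5/9$. The remaining interval is due to Ascher, DeVleming, Liu and Wang \cite{ADLW}, who glue local models obtained from moduli of surface pairs and from the Chow quotient. Spreading out transfers such results to all but finitely many unspecified primes. For the first steps in large characteristic, see also \cite{CTV}. What is new here is that no prime is excluded, and the construction in (3), which appears to be new over $\mathbb C$ as well.

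Our proof does not use the characteristic zero theorems. It starts from the observation that the bicanonical Chow point is polarized by $K+\frac7{10}\delta$ and the multiplication map by $K+\frac8{17}\delta$. The main work, done in \S\ref{S:GIT}, is to show that semistable limits of such pairs come from curves polarized by their dualizing sheaves. The estimates there are in the tradition of Mumford \cite{Mum}, Gieseker \cite{Gie} and Schubert \cite{Sch}. They require no classification of singularities, which is why small characteristics cause no trouble.

\section{$\alpha$-semistable curves}\label{S:ss}

A curve is connected, projective and of arithmetic genus four, over an algebraically closed field. A reduced double point with delta invariant $m$ has \emph{type $A_{2m-1}$} if it has two branches, and \emph{type $A_{2m}$} otherwise. In the first case it has the equation $y(y-x^m)=0$. In the second it has the equation $y^2=x^{2m+1}$ up to terms of higher weight, which cannot always be removed in characteristic two. Adding a monomial deforms type $A_n$ to type $A_{n-1}$. A singularity is \emph{separating} if normalizing it disconnects the curve.

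A connected subcurve of genus one is an \emph{elliptic tail} if it meets the rest of the curve in a single point, not necessarily a node. It is an \emph{elliptic bridge} if it meets the rest in two points, at least one of which is a node. A \emph{Weierstrass tail} is an irreducible subcurve $D$ of genus two that meets the rest in a single point $q$, with $h^0(D,\cO(2q))=2$. A \emph{double cover} is a curve that is finite and flat of degree two over $\bP^1$. The only nonreduced double cover is the split ribbon $y^2=0$.

A \emph{weight} $v$ on a vector space is a basis with a rational number attached to each member, and $|v|$ is the sum of these numbers. For a vector or a form $F$, we write $v(F)$ for the largest weight of a monomial of $F$, and $\ini F$ for the sum of the terms of that weight.

\begin{definition}\label{D:ss}
For $\alpha>5/9$, a curve is \emph{$\alpha$-semistable} if it is reduced, its dualizing sheaf is ample, and the following hold.
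\begin{enumerate}
\item Each singularity is a node, or has type $A_2$ and $\alpha\le9/11$, or type $A_3$ and $\alpha\le7/10$, or type $A_4$ and $\alpha\le2/3$, or is a separating $A_5$ and $\alpha\le19/29$.
\item There is no elliptic tail if $\alpha<9/11$, no elliptic bridge if $\alpha<7/10$, no Weierstrass tail if $\alpha<2/3$, and no separating node if $\alpha<19/29$.
\end{enumerate}
For $8/17<\alpha\le5/9$, the $\alpha$-semistable curves are the complete intersections in $\bP^3$ of a quadric $Q$ and a cubic $F$ such that
\begin{equation}\label{E:num}
(33\alpha-14)\,v(Q)+(34\alpha-16)\,v(F)\ge0
\end{equation}
for every choice of $F$ and every weight $v$ on the linear forms with $|v|=0$. For $\alpha=5/9$ we also include all double covers.
\end{definition}

For $2/3<\alpha<7/10$ these are the h-stable curves of \cite{HH2,HL}. Condition \eqref{E:num} is the numerical semistability of \cite{CMJL14}.

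\subsection{The ambient stack and its polarizations}

Let $\cD$ be the stack of reduced curves with at worst double points and ample dualizing sheaf. Let $\cI$ be the stack of $(2,3)$ complete intersections. Let $\cU$ be the union of $\cD$, $\cI$ and the split ribbon.

\begin{lemma}\label{L:U}
$\cU$ is open in the stack of all curves, and is smooth of finite type over $\Z$. The complement of $\SM_4$ has codimension at least two in each fibre.
\end{lemma}

\begin{proof}
All these curves are local complete intersections with $H^1(T^1)=0$. Indeed, $T^1$ has finite support in the first case, is a quotient of $\omega^2\oplus\omega^3$ in the second, and is a quotient of the pullback of $\cO_{\bP^1}(10)$ in the third. So they are unobstructed.

The stacks $\cD$ and $\cI$ are open and of finite type. The ribbon is smoothable, and its canonical cycle is twice a twisted cubic, which is Chow semistable \cite[Theorem~4.12]{Mum}. By Lemma~\ref{L:chow} below, whose proof does not use the present lemma, all nearby curves lie in $\cU$.

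Finally, non-nodal singularities form a proper closed subset of the irreducible set of singular $2$-jets of equations. Hence they occur in codimension at least two, both in versal deformations of plane singularities and among the pairs $(Q,F)$.
\end{proof}

By \cite[Theorem~1.1]{CFHR}, a line bundle on a reduced curve is globally generated (resp.\ very ample) if its degree on every subcurve $Y$ is at least $2p_a(Y)$ (resp.\ $2p_a(Y)+1$). It follows that on every curve of $\cU$, $\omega^2$ is globally generated and $\omega^4$ is very ample. Moreover, $\omega^2$ is very ample unless there is an elliptic tail attached at a node.

Put $\lambda_N=\det\pi_*\omega^N$ and $\kappa=\lambda_2-\lambda$, so that $\lambda_N=\binom N2\kappa+\lambda$. Then
\[
K+\alpha\delta=(2-\alpha)L_t,\qquad L_t:=\kappa-t\lambda,\qquad t=\frac{11-12\alpha}{2-\alpha}.
\]
We use $t$ and $\alpha$ interchangeably:
\[
\begin{array}{c|ccccccccc}
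\alpha&\frac9{11}&\frac7{10}&\frac23&\frac{19}{29}&\frac59&\frac{23}{44}&\frac12&\frac{29}{60}&\frac8{17}\\[3pt]\hline
t\rule{0pt}{11pt}&1&2&\frac94&\frac73&3&\frac{16}5&\frac{10}3&\frac{24}7&\frac72
\end{array}
\]
By Lemma~\ref{L:U}, $R(\alpha)$ may be computed on $\cU$. Write $\cU_s$ for the nonvanishing locus of a section $s$. Let $\cU(t)$ be the union of the $\cU_s$, over all sections $s$ of positive multiples of $L_t$. Multiplying sections shows that $\cU(t_1)\cap\cU(t_2)\subset\cU(t)$ for $t_1\le t\le t_2$.

We call $t$ \emph{good} if a multiple of $L_t$ has sections $s_0,\dots,s_r$ such that $\cU^\circ=\bigcup\cU_{s_i}$ is nonempty and has an adequate moduli space $M$, which the $s_i$ map finitely to $\bP^r_\Z$. We use the finiteness, base change and universal properties of adequate moduli spaces from \cite[Main Theorem]{Alp}.

\begin{lemma}\label{L:good}
Let $t$ be good.
\begin{enumerate}
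\item The ring $R(\alpha)$ is finitely generated, $\cU^\circ=\cU(t)$ and $M=\M_4(\alpha)$. Over a field $k$, the log canonical model is the adequate moduli space of $\cU(t)\otimes k$, and maps to $M\otimes k$ by a finite universal homeomorphism.
\item If $\cU(t)\subset\cU(t_1)$, then every $t'$ strictly between $t$ and $t_1$ is good, and $\cU(t')=\cU(t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The section ring of $L_t$ on $\cU^\circ$ is finite over $\Z[s_0,\dots,s_r]$. So each section of positive degree satisfies a homogeneous monic equation whose other coefficients lie in the ideal $(s_0,\dots,s_r)$. As $\cU$ is normal and irreducible, the section extends to $\cU$ and vanishes off $\cU^\circ$. This proves (1) over $\Z$. The stack $\cU^\circ\otimes k$ is nonempty because $M$ is proper and dominates $\Spec\Z$. Its adequate moduli space maps to $M\otimes k$ by a finite universal homeomorphism, so the same argument applies to it.

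For (2), let $s_j'$ generate a multiple of $L_{t_1}$ on $\cU(t)$, and use the products $s_i^a(s_j')^b$ for suitable $a,b>0$.
\end{proof}

\subsection{The GIT problem}\label{S:setup}

For a curve of $\cU$, put $V=H^0(\omega)$ and $W=H^0(\omega^2)$. Let $P\to\cU$ be the torsor of projective frames of $V$ and $W$, with group $G=PGL_4\times PGL_9$. The Chow form of the bicanonical cycle $Z\subset\bP^8$ and the multiplication $\mu:\Sym^2V\to W$ define an equivariant morphism
\[
\Phi:P\longrightarrow\mathbf P:=\bP(\text{Chow forms})\times\bP\big(\mathrm{Hom}(\Sym^2\Z^4,\Z^9)\big).
\]
The scheme $\overline J$ is the normalization of the closure of its image. For GIT over $\Z$, see \cite{Ses}.

The Chow form has degree $12$ in each of two vectors of $W$, and takes values in the Deligne pairing $\langle\omega^2,\omega^2\rangle=4\kappa$. Hence $\cO(1,0)$ and $\cO(0,1)$ descend to the following classes on $\cU$:
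\[
4\kappa-\tfrac83\lambda_2=\tfrac43L_2,\qquad \tfrac19\lambda_2-\tfrac12\lambda=\tfrac19L_{7/2}.
\]
For $\beta<2/3$ put $\gamma=3-\frac92\beta>0$. Then $\cO(\frac14,2\gamma)$ descends to
\[
\kappa-\beta\lambda_2-\gamma\lambda=(1-\beta)L_t,\qquad t=\frac{6-7\beta}{2-2\beta}\in(2,\tfrac72).
\]
The values $\beta=1/2$ and $\beta=0$ correspond to $t=5/2$ and $t=3$.

Call weights $v$ on $V$ and $w$ on $W$ \emph{compatible} if $w(\mu(ab))\le v(a)+v(b)$ for all $a,b$. By the Hilbert--Mumford criterion and \cite[Theorem~2.9]{Mum}, a pair $(Z,\mu)$ is semistable if and only if
\begin{equation}\label{E:HM}
\tfrac14e_w(Z)\le\beta|w|+\gamma|v|
\end{equation}
for all compatible weights. Here $e_w$ is Mumford's multiplicity, which we recall in \S\ref{S:tests}.

For $t=2$ and $t=1$ we drop $V$ and $\mu$, and use only the Chow form of $W=H^0(\omega^N)$, with $N=2$ and $N=4$ respectively, as in \cite{HH2,HM}. Its polarization is proportional to $L_{4/N}$, and the criterion is \eqref{E:HM} with $(\beta,\gamma)=(N/(2N-1),0)$. We keep the notation $P,G,\Phi,\mathbf P$.

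In all cases a general curve is semistable. Its Chow point is stable by \cite[Theorem~4.15]{Mum}, and the discriminant of the quadric $\ker\mu$ is a nonzero invariant of $\mu$.

\begin{theorem}\label{T:GIT}
Let $t=1$, or let $2\le t<7/2$ with $t\ne5/2$. Then $t$ is good. Moreover:
\begin{enumerate}
\item If $t\neq3$, then $P^{ss}=\Phi^{-1}(\mathbf P^{ss})$ is a scheme, finite over $\mathbf P^{ss}$, and $\cU(t)=[P^{ss}/G]$. This stack lies in $\cD$ if $t<3$, and in $\cI$ if $t>3$.
\item If $t\ge3$, a complete intersection with cycle $Z_1\subset\bP^3$ and quadric $Q$ lies in $\cU(t)$ if and only if, for all $v$,
\begin{equation}\label{E:HM3}
e_v(Z_1)+\beta\,v(Q)\le(3+\beta/2)|v|.
\end{equation}
The remaining curves of $\cU(3)$ are exactly the double covers.
\end{enumerate}
\end{theorem}

The proof is postponed to \S\ref{S:GIT}.

\subsection{Degenerations}

A \emph{degeneration} $C\rightsquigarrow C_0$ is a $\Gm$-equivariant family in $\cU$ over $\mathbb A^1$, with general fibre $C$ and special fibre $C_0$. For an equivariant line bundle $L$ on $\mathbb A^1$, let $\wt L$ be the order at $0$ of a nonzero invariant rational section. It depends only on the action on the special fibre. Restricting sections to $\mathbb A^1$ gives two rules:
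\begin{equation}\label{E:rules}
\begin{aligned}
&\text{if }\wt L_t<0,\text{ then }C\notin\cU(t);\\
&\text{if }\wt L_t=0,\text{ then }C\in\cU(t)\iff C_0\in\cU(t).
\end{aligned}
\end{equation}

\begin{lemma}\label{L:vary}
Let $t_0\ne3$ be one of the values in Theorem~\ref{T:GIT}. On each side of $t_0$, and arbitrarily close to it, there are good values $t$ with $\cU(t)\subset\cU(t_0)$. If $C\in\cU(t_0)$ lies in no $\cU(t)$ with $t>t_0$, then $C$ has a degeneration inside $\cU(t_0)$ with $\wt\lambda>0$.
\end{lemma}

\begin{proof}
The stack $\cU(t_0)$ is covered by finitely many $\cU_s=[\Spec A/G]$. Take their GIT quotients with respect to $\lambda$ or $-\lambda$. These glue to a scheme projective over the moduli space of $\cU(t_0)$. It is nonempty: $\lambda$ is semiample on $\SM_4$ \cite[V.2]{FC}, so a general curve lies in $\cU(t)$ for every $t<7/2$.

If $f$ is a section of $\pm m\lambda$ on $\cU_s$, then for $n\gg0$ the product $s^nf$ extends to $\cU$ and vanishes off $\cU_s$. Finitely many such products, all of the same degree, show that the corresponding $t$ is good. The last assertion is the Hilbert--Mumford criterion on $\Spec A$ \cite{Kem}.
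\end{proof}

\section{Construction of the log canonical models}\label{S:models}

We now show that $\cU(t)$ consists exactly of the $\alpha$-semistable curves. We prove the two inclusions for $t<3$, and then treat $t\ge3$.

\subsection{For $t<3$, curves of $\cD\cap\cU(t)$ are $\alpha$-semistable}\label{S:unstable}

We use the \emph{atoms} of \cite{AFS16,AFSvdW}. They are the affine curves in the table below, completed by smooth points at infinity and attached there by nodes. The last one is attached at only one of its two points at infinity.
\[
\begin{array}{c|c|l|c|c|c}
&\text{atom}&\text{subcurve}&H^0(\omega)&H^0(\omega_{\log}^2)&t_i\\\hline
A_2&y^2=x^3&\text{elliptic tail}&1&0,2&1\\
A_3&y(y-x^2)=0&\text{elliptic bridge}&1&0,0,1,2&2\\
A_4&y^2=x^5&\text{Weierstrass tail}&1,3&0,1,2,4,6&9/4\\
A_5&y(y-x^3)=0&\text{other genus two tail}&1,2&0,1,2,3,4&7/3
\end{array}
\]
The two columns of integers are the weights of $\Gm$ on differentials and on log quadratic differentials, when the cotangent line at an attaching point has weight one. The atoms occur in two kinds of degenerations.

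(a) A smooth subcurve as in the third column, or any Weierstrass tail, has an equation $y^2+h(x)y=f(x)$ with the attaching points at infinity. If it is attached by nodes, rescaling $x$ and $y$ degenerates it to the atom. By the table, $\wt L_t$ is $1-t$, $2-t$, $9-4t$ or $7-3t$.

(b) Let $p$ be an $A_2$, an $A_3$, an $A_4$, or a separating $A_5$ with a $\bP^1$ on one side. Let $\widetilde C$ be the normalization at $p$. Blow up $\widetilde C\times\mathbb A^1$ at the points over $(p,0)$, and restore the singularity along the proper transforms of the corresponding sections. In the limit the local ring is replaced by its ring of lowest order terms, so the exceptional curves form the atom. Then contract the components on which $\omega$ is not ample. These are rational curves with two nodes and, in the last case, the original $\bP^1$. The resulting degeneration has the weights opposite to those in (a). A general form of this construction is given in \cite{TV}.

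Since $\cU(t)$ is open, a curve lies outside it as soon as some generization does, and the singularities of a curve of $\cD$ can be deformed independently. So (b) excludes $A_{\ge2}$ for $t<1$, $A_{\ge3}$ for $t<2$, $A_{\ge4}$ for $t<9/4$, and an $A_5$ that cuts off a $\bP^1$ for $t<7/3$. Likewise (a) excludes each nodally attached subcurve in the table for $t>t_i$.

An elliptic tail attached at a tacnode is excluded for $t=2$ by (b) and \eqref{E:rules}, because the limit has a nodally attached elliptic tail. For $t>2$ it is excluded by deforming the tacnode to two nodes.

It remains to exclude three curves for $2<t<3$:
\begin{enumerate}
\item[(i)] two elliptic curves meeting in a node and a tacnode;
\item[(ii)] a Weierstrass tail meeting a $\bP^1$ in an $A_5$;
\item[(iii)] an irreducible curve whose only singularity is an $A_5$.
\end{enumerate}
Indeed, two genus one curves meeting in an $A_5$ deform to (i). A nonseparating $A_5$, or any $A_{\ge6}$, deforms to (iii). Every other configuration forbidden by Definition~\ref{D:ss} contains an elliptic tail already considered.

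Choose a divisor $\sum c_jq_j$ on the normalization, and put
\[
v(a)=\max_j(c_j-\ord_{q_j}a)^+,\qquad w(f)=\max_j(2c_j-\ord_{q_j}f)^+.
\]
These weights are compatible. In (i), take $c_j=1$ over the node and $c_j=2$ over the tacnode. In (ii) and (iii), take $c_j=5$ and $c_j=3$ respectively over the $A_5$. After normalizing these points, $\omega$ becomes $\cO(\sum c_jq_j)$ on each component of positive genus, so that $v$ and $w$ are pole orders. Riemann--Roch and Lemma~\ref{L:ew} give
\[
\begin{array}{c|c|c|c|c}
&e_w/4\ge&|v|&|w|&\beta|w|+\gamma|v|\\\hline
\text{(i)}&10&3&15&9+3\beta/2\\
\text{(ii)}&25+9&11&51&33+3\beta/2\\
\text{(iii)}&18&6&26&18-\beta
\end{array}
\]
In detail, the weights on $V$ are $(0,0,1,2)$, $(0,2,4,5)$ and $(0,1,2,3)$. Those on $W$ are $(0,0,1,1,2,2,2,3,4)$, $(0,2,4,5,6,7,8,9,10)$ and $(0,1,2,2,3,3,4,5,6)$. Each row violates \eqref{E:HM} for $0<\beta<2/3$.

\subsection{For $t<3$, $\alpha$-semistable curves lie in $\cU(t)$}\label{S:stable}

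\begin{lemma}\label{L:persist}
Let $t_i$ be a value in the table of atoms. Let $C\rightsquigarrow C_0$ be a degeneration with $\wt\lambda>0$, where $C_0$ satisfies Definition~\ref{D:ss} at $t_i$. According as $t_i=1$, $2$, $9/4$ or $7/3$, the curve $C$ has an elliptic tail, an elliptic bridge, a Weierstrass tail or a separating node. Moreover, no h-stable curve has a nontrivial $\Gm$-action.
\end{lemma}

\begin{proof}
We use the basin of attraction method of \cite{HH2}. A deformation parameter of a singularity of $C_0$ with $\wt\le0$ vanishes along the family. Hence a node with cotangent lines $\psi,\psi'$ persists in $C$ if $\wt(\psi+\psi')\ge0$. A tacnode $p$ persists if the weight $a_p$ of its tangent line is negative, because its deformation parameters are sections of positive powers of that line. This includes characteristic two, where $T^1$ has the basis $1,x,y,xy$.

A component moved by $\Gm$ is rational, and at most two points of its normalization lie over singular points. At an $A_3$ or an $A_5$, the two branches have the same weight.

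If $t_i=1$, the moving components are $A_2$-atoms. One of them has positive weight, and its node persists.

Now let $t_i\ge2$. There are no elliptic tails, and hence no separating tacnodes. A closed cycle of rational curves joined by tacnodes has three components, and admits no action because the weights alternate in sign. So each tacnode on a moving component lies on a \emph{rosary}, that is, a chain of rational curves joined by $j$ tacnodes and attached by nodes at both ends. The rosary contributes $\sum a_p$ to $\wt\lambda$, and the $a_p$ alternate in sign. Counting the genus leaves three cases. For $j=1$ the rosary is an elliptic bridge with connected complement. For $j=2$ its complement is an elliptic bridge. For $j=3$ its ends are glued together, and this node and the middle tacnode cut out an elliptic bridge. In particular, there are no rosaries if $t_i>2$, and h-stable curves have no moving components.

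Let $t_i=2$. Some rosary $E$ contributes positively, so $j$ is odd. If $j=3$, the node and the middle tacnode persist. If $j=1$ and both nodes persist, we are also done. Otherwise $E$ meets a second rosary $E'$, whose nearest tacnode $p$ has negative weight, of absolute value larger than the weight of $E$. Then $p$ persists. If $E'$ has two tacnodes, then $C_0=E\cup E'$ and the far end of $E'$ has positive weight. If it has one, then $C_0$ is a cycle of three curves of genus one, and the third is a rosary of positive weight since $\wt\lambda>0$. In both cases the other node of $E$ persists. Together with $p$ it cuts out an elliptic bridge in $C$.

Let $t_i>2$. The moving components form $A_4$- or $A_5$-atoms, unless $C_0$ consists of a rational curve with an $A_4$ or an $A_5$ at each fixed point, and a $\bP^1$ attached at each $A_5$. In that event either the two singularities have the same type and $\wt\lambda=0$, or $t_i=7/3$ and there is a Weierstrass tail. Both are impossible.

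So $C_0$ is a union of two genus two curves at a node, each of them fixed pointwise or an atom. The atoms have type $A_4$ if $t_i=9/4$, and type $A_5$ if $t_i=7/3$. Thus $\wt\lambda$ is $4$ or $3$ times $\wt(\psi+\psi')$, and the node persists. If $t_i=9/4$, take an atom with $\wt\psi>0$. On the corresponding family of irreducible tails, the Wronskian $\det(H^0(\omega)\to\omega|_{2q})$ is a section of $3\psi-\lambda$. This bundle has weight $-\wt\psi<0$. So the Wronskian vanishes, and $C$ has a Weierstrass tail.
\end{proof}

\begin{proposition}\label{P:low}
Every $t<3$ is good, and $\cU(t)$ is the stack of $\alpha$-semistable curves.
\end{proposition}

\begin{proof}
Take a good $t$ slightly less than $1$, as in Lemma~\ref{L:vary}. By \S\ref{S:unstable}, $\cU(t)\subset\SM_4$. Equality holds because $\cU(t)$ has a proper moduli space. Since $\lambda$ is semiample on $\SM_4$, the proof of Lemma~\ref{L:good}(2) extends this to every smaller $t$. We now cross the values $t_i$ in increasing order.

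Let $C$ satisfy Definition~\ref{D:ss} at $t_i$. We show that $C\in\cU(t_i)$, by induction on the number of singularities of the type first allowed at $t_i$. If there are none, then $C$ is semistable in the preceding interval, and Lemma~\ref{L:vary} applies. Otherwise apply (b) to one of them, obtaining $C_0$. Replace the new atom by a smooth subcurve as in the table, obtaining a curve $C_1$ that degenerates to $C_0$ by (a). Both degenerations have $\wt L_{t_i}=0$.

The curve $C_1$ again satisfies the definition at $t_i$. Indeed, a forbidden tail of $C_1$ cannot contain the new subcurve, so it is a tail of the same kind in $C$. For $t_i>2$, an elliptic bridge of $C_1$ is a bridge of $C$ unless it meets the new genus two tail, and in that case it cuts off an elliptic tail of $C$. By induction $C_1\in\cU(t_i)$, so $C\in\cU(t_i)$ by \eqref{E:rules}.

Next consider the open interval from $t_i$ to the following critical value. Theorem~\ref{T:GIT} and Lemma~\ref{L:vary} provide good values $t$ in it, arbitrarily close to its right end, with $\cU(t)\subset\cD$. By \S\ref{S:unstable} and what we have just proved, $\cU(t)\subset\cU(t_i)$. By Lemma~\ref{L:good}(2), every value in the interval is good and $\cU(t)$ is constant there. This includes $t=5/2$. Finally, a curve satisfying the definition in this interval lies in $\cU(t_i)$, and therefore in $\cU(t)$ by Lemmas~\ref{L:vary} and~\ref{L:persist}.
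\end{proof}

\subsection{Complete intersections}\label{S:ci}

Let $t\ge3$, so that $\beta\le0$. Condition \eqref{E:num} reads
\begin{equation}\label{E:num2}
(3-\beta)\,v(Q)+2v(F)\ge0\qquad(|v|=0).
\end{equation}

\begin{proposition}\label{P:high}
A complete intersection $C$ lies in $\cU(t)$ if and only if it satisfies \eqref{E:num2}. For $3<t<7/2$, the stack $\cU(t)$ changes precisely at $\beta=-2/3,-2,-6$, that is, at $t=16/5,10/3,24/7$.
\end{proposition}

\begin{proof}
The Chow form of $C$ is a resultant, of degree $3$ in $Q$ and degree $2$ in $F$. So for $|v|=0$ we have $-e_v(Z_1)\le3v(Q)+2v(F)$, with equality if $\ini Q$ and $\ini F$ are coprime. Let $I$ and $I'$ be the intervals of $\beta\le0$ on which \eqref{E:HM3} and \eqref{E:num2} hold. Then $I\subset I'$.

Up to conjugacy only finitely many state polytopes occur, so $I$ is cut out by finitely many weights. Suppose that $I$ is nonempty. If an endpoint of $I$ is cut out by $v$, then the limit of $(Z_1,Q)$ under $v$ is semistable at that endpoint. By Lemma~\ref{L:ci}, the flat limit of $C$ is a complete intersection. So $\ini Q$ and $\ini F$ are coprime for a suitable $F$, and $v$ cuts out the same endpoint of $I'$. Hence $I=I'$.

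It remains to show that $I\neq\emptyset$ whenever $I'\ne\emptyset$.

\emph{$Q$ is smooth.} Then $v(Q)\ge0$ for all $v$. If $v(Q)=0$, then $\ini Q$ is smooth, so $-e_v(Z_1)=2v(F)\ge0$ for a suitable $F$. Thus \eqref{E:HM3} holds for $\beta\ll0$.

\emph{$Q$ is reducible.} The weight $(-3,1,1,1)$ excludes $Q=x_0^2$, so let $Q=x_0x_3$. The weight $(-1,1,1,-1)$ and its small perturbations force $\beta=0$, and force $F(0,x_1,x_2,0)$ to have three distinct roots. Under this weight, $C$ has the same limit as a union of two smooth plane cubics through these three points, and both degenerations have $\wt L_3=0$. That union lies in $\cU(t)$ for all $t<3$ by Proposition~\ref{P:low}. It lies in $\cU(3)$ because semistability in $\mathbf P$ is a closed condition on the polarization. So $C\in\cU(3)$.

\emph{$Q=x_0x_2-x_1^2$.} If $F$ has no term divisible by $x_3^2$, the weight $(-1,-1,-1,3)$ shows that $I'=\emptyset$. Otherwise, either $x_3^3$ occurs in $F$, or we may assume that the coefficient of $x_3^2$ is $x_1$ or $x_0$. In the last case we distinguish whether $x_2^2x_3$ occurs. After scaling, this gives four degenerations, each with $\wt L_t=0$ at the stated $\beta$:
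\[
\begin{array}{c|c|c|c}
v&\ini F&\beta&T\\\hline
(-1,-1,-1,3)&x_3^3&-6&(3,6,3,0)\\
(-1,-1,-1,3)&x_1x_3^2&-2&(3,4,3,2)\\
(-7,-3,1,9)&x_3(x_0x_3+x_2^2)&-2/3&(3,\frac{10}3,3,\frac83)\\[2pt]
(-3,-1,1,3)&x_0x_3^2+ax_1x_2x_3+bx_2^3&0&(3,3,3,3)
\end{array}
\]
Here $(a,b)\ne(0,0)$, since otherwise adding $\epsilon(-1,0,1,0)$ to $v$ gives $I'=\emptyset$.

We claim that each limit is semistable at its $\beta$. It is fixed by a torus with distinct characters on the $x_i$, so by Kempf's theorem \cite{Kem} we need only test diagonal weights, as in \cite{MS}. Its components are monomial curves. For these, $e_v$ is twice the area under a Newton polygon, so the trapezoid rule gives $e_v\le\langle\tau,v\rangle$ for the following vectors $\tau$:
\[
\begin{array}{ll}
\text{the conic:}&(1,2,1,0),\\
\text{the two rulings:}&(1,0,0,1)\text{ and }(0,0,1,1)\text{ respectively},\\
\text{a twisted cubic:}&\text{both }(1,2,2,1)\text{ and }(3,0,0,3),\\
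\text{the quartic in the third row:}&\text{both }(1,2,3,2)\text{ and }(4,0,0,4).
\end{array}
\]
Summing over the components gives $e_v(Z_1)\le\langle T,v\rangle$. In the third row we combine the two bounds for the quartic with coefficients $\frac23,\frac13$. In the fourth row we average the two bounds for one twisted cubic, and use $(1,2,2,1)$ for the residual curve, which is a twisted cubic or a conic and a ruling. In every row
\[
T+\tfrac\beta2(1,2,1,0)=(3+\tfrac\beta2)(1,1,1,1).
\]
Since $v(Q)\ge\frac12(v_0+2v_1+v_2)$, this proves \eqref{E:HM3}. By \eqref{E:rules}, $I\ne\emptyset$.

Suppose finally that $\cU(t)$ changes at some $\beta<0$. By the second paragraph, there is a semistable complete intersection fixed by a weight with $v(Q)\ne0$. It is semistable for this $\beta$ only. Its quadric is singular and irreducible, so $\beta$ appears in the table. Conversely, each limit in the table is semistable only for its own $\beta$.
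\end{proof}

\subsection{Proof of Theorem~\ref{T:main} and Corollary~\ref{C:Xi}}

By Theorem~\ref{T:GIT} and Propositions~\ref{P:low} and~\ref{P:high}, every $t<7/2$ is good and $\cU(t)=\SM_4(\alpha)$. So (1) follows from Lemma~\ref{L:good}.

The critical values can be read off from Definition~\ref{D:ss} and Proposition~\ref{P:high}. The inclusions $\cU(t\pm\epsilon)\subset\cU(t)$ follow from Lemma~\ref{L:vary}, or from variation of GIT on $\mathbf P$ when $t=3$. Let $s^\pm$ be sections of multiples of $L_{t\pm\epsilon}$. Products of their powers show that $\Spec\Gamma(\cU_{s^+s^-},\cO)$ is an open subset of every model strictly between $t-\epsilon$ and $t+\epsilon$, with preimage $\cU_{s^+s^-}$. Hence the induced morphisms are isomorphisms over the image of $\cU(t-\epsilon)\cap\cU(t+\epsilon)$. In particular they are birational.

For $24/7<t<7/2$, every curve of $\cU(t)$ lies on a smooth quadric. The discriminant of the quadric is a section of $4L_{7/2}$ on $\cU$, and it has no zero on $\cU(t)$. As $\cU(t)$ has only constant functions, $\M_4(8/17)=\Spec\Z$. A nonzero section for some $t'>7/2$, multiplied by sections of multiples of $L_t$, would give independent sections of a multiple of $L_{7/2}$. So there is none. The same argument works over a field, and (2) follows.

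For $t\in(2,7/2)$ other than $5/2$ and $3$, the scheme $P^{ss}$ is normal, and is finite and birational over its image. So $P^{ss}=\overline J^{ss}$, which gives (3). For the two remaining values, both $\overline J/\!\!/G$ and $\M_4(\alpha)$ are normal, and are birational images of a neighbouring model under a morphism given by $L_t$. Hence they agree.

As for the corollary, $\Xi$ is the morphism of (2) for $\alpha_c=2/3$. An h-stable curve without a Weierstrass tail is semistable on both sides of $2/3$, so $\Xi$ is an isomorphism near it. By (a), curves that differ only in a Weierstrass tail have the same image. They are distinct points of $\M_4^{hs}$, since by Lemma~\ref{L:persist} all orbits of h-stable curves are closed in $P^{ss}$. So $\Xi$ has positive dimensional fibres along their locus.\qed

\section{GIT of bicanonical curves with multiplication}\label{S:GIT}

In this section we prove Theorem~\ref{T:GIT}. Let $R$ be a complete discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field. Let $C$ be a smooth nonhyperelliptic curve over its fraction field. Let $V$ and $W$ be lattices in $H^0(\omega_C)$ and $H^0(\omega_C^N)$, with reductions $V_0$ and $W_0$, such that the limit $(Z,\mu)$ is semistable. We allow finite extensions of $R$ and rescaling of the lattices. When $\gamma>0$, we arrange that $V^2\subset W$ and $V^2\not\subset\pi W$. Our aim is to show that the lattices come from a family in $\cU$.

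\subsection{Unstable cycles}\label{S:tests}

The multiplicity $e_w$ is additive in the cycle and nondecreasing in $w$. Adding a constant $c$ to $w$ adds $2c\deg Z$ to it.

\begin{lemma}\label{L:ew}
Let $w\ge0$, and let $B$ be a smooth curve with a map of degree $n$ to projective space. Suppose that $\ord_{q_j}f\ge m_j(c_j-w(f))$ for all linear forms $f$, where the $q_j\in B$ are distinct and $m_j,c_j>0$. Then
\[
e_w(B)\ge2\int_0^\infty\min\Big\{n,\sum_jm_j(c_j-s)^+\Big\}\,ds.
\]
The right side equals $\sum m_jc_j^2$ if $\sum m_jc_j\le n$.
\end{lemma}

\begin{proof}
We may assume that $w$ is integral. Let $\mathcal J$ be the ideal on $B\times\mathbb A^1$ generated by the $z^{w(f)}f$, where $z$ is the coordinate on $\mathbb A^1$. By \cite[\S2]{Mum}, the colength of $H^0(\mathcal J^m(m))$ in $H^0(\cO(m))$ is $e_wm^2/2+O(m)$. In a section of $\mathcal J^m(m)$, the coefficient of $z^i$ vanishes at $q_j$ to order at least $m_j(mc_j-i)$. Apply Riemann--Roch and sum over $i$.
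\end{proof}

Assume that $\beta>0$ until \S\ref{S:neg}. Let $X$ be the normalization of the closure of $C$ in $\bP(W)$, and let $\cM$ be the pullback of $\cO(1)$. By the reduced fibre theorem \cite{BLR}, we may assume that $X_0$ is reduced. It is connected of genus four, and pushes forward to $Z$.

The cycle $Z$ is nondegenerate. Otherwise we violate \eqref{E:HM} by giving weight $-1$ to a linear form vanishing on it, and weight $0$ to everything else. Hence $W=H^0(X,\cM)$.

Call $\xi\in Z$ a \emph{base point} if the image of $\mu$ vanishes there. When $\gamma=0$, every point counts as a base point. Take $v=0$, and $w=(1,0,\dots,0)$ with weight $0$ on the forms vanishing at $\xi$. This gives
\begin{equation}\label{E:base}
\mult_\xi Z\le4\beta<3\qquad\text{at every base point.}
\end{equation}

For a proper subcurve $Y\subset X_0$, put
\[
n=\deg\cM|_Y,\qquad u=\dim W_0|_Y,\qquad r=\dim V_0|_Y,\qquad h=p_a(Y).
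\]
Here $a\in V_0$ is said to vanish on $Y$ if $a^2$ does, in which case all products $ab$ do. For each component $B\not\subset Y$, put $n_B=\deg\cM|_B$. If $B$ maps into the linear span $\langle Y\rangle$, put $\theta_B=n_B$. Otherwise let $2\theta_B$ be the degree of the divisor cut by $\langle Y\rangle$ on the normalization of $B$. Then $\theta=\sum\theta_B$ is a positive multiple of $1/2$.

Give weight $0$ to the sections vanishing on $Y$, and weights $w=2$ and $v=1$ to the others. Lemma~\ref{L:ew} and \eqref{E:HM} give
\begin{equation}\label{E:sub}
n+\theta\le2\beta u+\gamma r.
\end{equation}

We use Clifford's theorem in the following form. Let $\mathcal N$ be a line bundle on a reduced curve $Y$. Suppose that $H^1(Y,\mathcal N)\ne0$, and that $H^1$ vanishes on every proper subcurve. Then $Y$ is connected, and every nonzero map $\mathcal N\to\omega_Y$ is injective. So $\deg\mathcal N\le2h-2$. Moreover, the pairing $H^0(\mathcal N)\times\mathrm{Hom}(\mathcal N,\omega_Y)\to H^0(\omega_Y)$ has no zero divisors. If $h^0(\mathcal N)\ne0$, it follows that $h^0+h^1\le h+1$, that is, $h^0(\mathcal N)\le\frac12\deg\mathcal N+1$.

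\subsection{The Chow point alone}

\begin{proposition}\label{P:N}
Let $N\in\{2,4\}$ and $(\beta,\gamma)=(N/(2N-1),0)$. Then $X_0\in\cD$ and $\cM\simeq\omega_X^N$.
\end{proposition}

\begin{proof}
By \eqref{E:base}, $Z$ and $X_0$ have multiplicity at most two everywhere. So $X$ is Gorenstein, and $\cM=\omega_X^N(E)$ for a vertical Cartier divisor $E$. A multiple component of $Z$ would be its entire support, and would have degree too small to span. So $Z$ is reduced.

Suppose that $H^1(X_0,\cM)\ne0$, and take a minimal subcurve $Y$ on which $\cM$ is special. It is proper, and $u\le n/2+1$. As $Z$ is reduced, this forces $u\ge3$ and $n\ge4$. But \eqref{E:sub} gives $n<\frac43(n/2+1)$, a contradiction. So $\cM$ is nonspecial on every subcurve.

Suppose that $E$ is not a multiple of $X_0$. Let $Y$ be a connected component of the locus where its coefficient is largest. Let $k=\sum k_B$, where $k_B\le5$ is the length of $Y\cap B$. Then $n\le N(2h-2+k)-k$ and $u\le n+1-h$. So \eqref{E:sub} yields
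\[
(2N-1)\theta\le(N-1)k.
\]
Hence $\theta_B<k_B/2$ for some $B$. This $B$ lies in $\langle Y\rangle$, and is a line or a conic with $k_B>2n_B$.

Apply \eqref{E:sub} to $B$, using B\'ezout's theorem for the components in its span. We find that $B$ meets the rest of $X_0$ in length at most $(2n_B+4N)/(2N-1)$. This leaves only $N=2$, $n_B=1$ and $k_B=3$, with $B$ meeting nothing but $Y$. But then $E\cdot B\ge0$, so $n_B\ge2\deg\omega_X|_B=2$, a contradiction.
\end{proof}

\subsection{Adding the multiplication map}

\begin{proposition}\label{P:key}
Let $0<\beta<2/3$ with $\beta\ne1/2$, and let $\gamma=3-\frac92\beta$. Then $X_0\in\cD$, and up to scaling $V=H^0(\omega_X)$ and $W=H^0(\omega_X^2)$.
\end{proposition}

\begin{proof}
After extending $R$, we can write $\cM=\cO(2K_X+2E)$ for an integral vertical Weil divisor $E$. We may assume that its largest coefficient is $0$. Put $\cL=\cO(K_X+E)$, so that $V\subset H^0(\cL)$. If a nonzero $a\in V_0$ vanished on $X_0$, then giving it weight $-1$ would violate \eqref{E:HM}. So $V=H^0(\cL)$.

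Away from the base points, $\cL$ is invertible and generated by $V$. Over a base point, $X$ is Gorenstein by \eqref{E:base}. So a point where $\cL$ is not invertible is a double point of $X_0$ over a base point, and it lies on two components whose coefficients in $E$ differ.

\smallskip
\emph{Step 1: lines.} Let $\Gamma$ be a line of multiplicity $m$ in $Z$. If $a,b\in V_0$ were independent on $\Gamma$, then so would be $a^2,ab,b^2$. Hence $r\le1$ for the subcurve over $\Gamma$, and $\Gamma$ contains a base point. By \eqref{E:base} and \eqref{E:sub},
\begin{equation}\label{E:line}
m\le4\beta,\qquad m+\theta\le4\beta+\gamma=3-\beta/2<3.
\end{equation}

\smallskip
\emph{Step 2: a special subcurve.} In Steps 2--4 we suppose that $E\ne0$ and derive a contradiction. Let $Y_0\subsetneq X_0$ be the union of the components not in the support of $E$. For $Y\subset Y_0$, the restriction $\cL_Y$ of $\cL$ modulo torsion is a line bundle, since $Y$ is smooth wherever $\cL$ is not invertible. The inclusion $\pi^{-1}\cL\subset\omega_X(Y_0)$ and the residue give a map
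\begin{equation}\label{E:res}
\cL_{Y_0}\longrightarrow\omega_{Y_0},
\end{equation}
which is an isomorphism at the smooth points of $X_0$. So $H^1(\cL_{Y_0})\ne0$.

Choose $Y\subset Y_0$ minimal such that $\cL_Y$ or $\cM|_Y$ is special. Put $d=\deg\cL_Y$. Then $n=2d+c$, where $c$ is the length of the cokernel of $\cL_Y^2\to\cM|_Y$. By Clifford's theorem, one of the following holds:
\begin{enumerate}
\item[(A)] $\cM|_Y$ is special, and $u\le n/2+1$;
\item[(B)] $\cM|_Y$ is nonspecial, $u\le n+1-h$, and $d\le2h-2$.
\end{enumerate}
If $r\ge1$, then $\cL_Y$ is special in case (A) too, since a section gives a nonzero composite $\cL_Y\to\cM|_Y\to\omega_Y$. So in both cases
\begin{equation}\label{E:cliff}
d\ge2r-2\ \text{ if }r\ge1,\qquad\text{and}\qquad n\ge4r-4.
\end{equation}

\smallskip
\emph{Step 3: the case $\beta<1/2$.} The base points are now smooth, so $\cL$ is invertible and every $n_B$ is even. By \eqref{E:line}, $Z$ contains no line, so $u\ge3$. In both (A) and (B) we get $n\ge4$ and $u\le\frac34n$.

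Pick a component $B\not\subset Y$ and a point $q$ of its normalization lying over $Y$. Modify the weights used in \eqref{E:sub} by giving $w=1$ to a section that vanishes on $Y$ and has a simple zero at $q$, if there is one. The weights remain compatible, and $e_w(B)\ge4$. Therefore $n+1\le\beta(2u+1)+\gamma r$, and
\[
1-\beta\le(1-\tfrac32\beta)(3r-n).
\]
So $3r-n\ge2$. Together with \eqref{E:cliff} and $n\ge4$, this gives $r=2$, $n=4$ and $u=3$.

Let $a,b$ be a basis of $V_0|_Y$. The quadratic form $a^2\cdot b^2-(ab)^2$ on the plane $\langle Y\rangle$ vanishes on the image of $Y$. It is not zero, for otherwise $a^2,ab,b^2$ would be proportional and some nonzero combination of $a,b$ would have square zero on $Y$. So $Z$ contains a smooth conic with multiplicity at least two.

This conic meets another component of $Z$ at some point $\xi$, which is not a base point by \eqref{E:base}. Choose a branch at $\xi$ of each of the two components. Let $w$ be $0$ on the sections vanishing to order at least two on both branches, $1$ on the other sections vanishing at $\xi$, and $2$ on the rest. Let $v=(1,0,0,0)$, with weight $0$ on the sections vanishing at $\xi$. Then $|w|\le4$. Both components have degree at least two, so $e_w\ge12$. Now \eqref{E:HM} gives $3\le3-\beta/2$, a contradiction.

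\smallskip
\emph{Step 4: the case $\beta>1/2$.} We first show that
\begin{equation}\label{E:c}
c\le3\theta.
\end{equation}
Write $c=\sum c_p$, summing over the points of $Y$ where $\cL$ is not invertible. At such a point $X$ is Gorenstein, so the identity $\cL=\mathcal Hom(\cL,\cM)$ restricts to $X_0$. Hence the image of $\cL\otimes\cL$ in $\cM|_{X_0}$ is given by the trace ideal of $\cL|_{X_0}$. The trace ideal of a torsion free sheaf of rank one contains the conductor. So $c_p$ is at most the intersection multiplicity of the two branches at $p$.

Let $c_B$ be the sum of the $c_p$ with $p\in B$. Then $c_B\le5$, as the genus is four. We check that $c_B\le3\theta_B$. This is clear if $B$ does not map into $\langle Y\rangle$, or if $n_B\ge2$. Otherwise $\theta_B=1$, and $B$ maps isomorphically onto a line $\Gamma$, of multiplicity $m\le2$ in $Z$. If $m=1$, then \eqref{E:line} shows that $c_B\le3$. If $m=2$, then $\Gamma$ meets the rest of $Z$ in a point that is not a base point. So $\Gamma$ has a single base point, which is a simple zero of some $a^2$. At most one $p$ lies over it, and both branches at $p$ map isomorphically to $\Gamma$. Thus $c_B\le1$. This proves \eqref{E:c}.

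Next we exclude case (A) with $n=2$ and $\theta=1/2$. Here $c=0$ and $d=1$, so $Y$ is irreducible and covers a line twice. It meets the rest of $X_0$ in a single reduced point $p$, on a component $B$. By \eqref{E:base}, $p$ does not lie over a base point. So some $a\in V_0$ vanishes on $Y$ at exactly one point $q\ne p$, and $q$ is a smooth point of $X_0$. Since $\cL_Y(q)=\cM|_Y$ is globally generated, duality shows that every map $\cL_Y\to\omega_Y$ vanishes at $q$. If $B\not\subset Y_0$, this contradicts \eqref{E:res}. If $B\subset Y_0$, then $\cL=\omega_X$ near $Y$. So $d=2h-1$ and $h=1$, and then $\cM|_Y$ is nonspecial, again a contradiction.

Now regard $D(\beta)=n+\theta-2\beta u-\gamma r$ as an affine function of $\beta$. We have
\[
D(\tfrac12)=n-u+\theta-\tfrac34r,\qquad
3D(\tfrac23)=3n+3\theta-4u\ge\begin{cases}n+3\theta-4&\text{in case (A)},\\3\theta-c&\text{in case (B)}.\end{cases}
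\]
Note that $u\ge2$, so $n\ge2$ in case (A). By \eqref{E:cliff}, $n-u\ge r-1$ in both cases.

Suppose that $\theta\ge1$. Then $D(\frac23)\ge0$ and $D(\frac12)\ge\theta-1+r/4\ge0$. If $D(\frac12)=0$, then $\theta=1$ and $u=n+1$. This is case (B) with $h=0$, where $c=n-2d\ge5$, contrary to \eqref{E:c}. So $D(\frac12)>0$.

Suppose that $\theta=1/2$, so that $c\le1$. In case (A) we have shown that $n\ge3$. In case (B) we have $h\ge2$, since otherwise $d=0$, $n=h=1$ and $u\le1$. In both cases $n>u$ and $D(\frac23)>0$. Also
\[
D(\tfrac12)\ge\max(1,r-1)+\tfrac12-\tfrac34r\ge0.
\]

Thus $D(\beta)>0$ for $1/2<\beta<2/3$, which contradicts \eqref{E:sub}.

\smallskip
\emph{Step 5: singularities.} We have proved that $\cL=\omega_X$. Hence $X$ is Gorenstein and $\omega_X$ is ample. Suppose that $p\in X_0$ has multiplicity $e\ge3$. It does not lie over a base point. Being Gorenstein, it has embedding dimension at most $e-1$.

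Every component $B$ satisfies $\deg\omega_X|_B\ge m:=\mult_pB$. This is clear if $m\le1$ or $B=X_0$. Otherwise the degree is $2p_a(B)-2+k\ge2m-4+k$, where $k\ge1$ is the length of the intersection of $B$ with the rest of $X_0$. This suffices unless $m=2$ and $k=1$. In that case two subcurves meet in the reduced Gorenstein point $p$, so $p$ is a node, contrary to assumption.

Let $w$ be $2$, $1$, $0$ on the sections of $\mathfrak m_p$-adic order $0$, $1$, $\ge2$ respectively, and let $v=(1,0,0,0)$ as in Step 3. Then $|w|\le e+1$, and $e_w\ge4e$ by Lemma~\ref{L:ew}. So \eqref{E:HM} gives $(1-\beta)e\le3-\frac72\beta<3(1-\beta)$, a contradiction.
\end{proof}

\subsection{Canonical cycles}\label{S:neg}

Let $\beta<0$. Then $\mu$ is surjective. Otherwise, weight $1$ on a complement of its image and weight $0$ elsewhere would violate \eqref{E:HM}. So $W_0=\Sym^2V_0/Q$ for a quadric $Q$, and $Z$ is the Veronese image of the limit $Z_1\subset\bP^3$ of the canonical cycles.

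For fixed $v$, the strongest instance of \eqref{E:HM} comes from the largest compatible $w$, which is the weight induced from $\Sym^2V_0$. It has $e_w(Z)=4e_v(Z_1)$ and $|w|=5|v|-v(Q)$. So for surjective $\mu$, semistability is equivalent to \eqref{E:HM3}. This is the Hilbert--Mumford criterion for the pair $(Z_1,Q)$. For $\beta=0$, it is the Chow semistability of $Z_1$.

\begin{lemma}\label{L:ci}
Suppose that a $(2,3)$ complete intersection over the fraction field of $R$ has a limit $(Z_1,Q)$ satisfying \eqref{E:HM3} for some $\beta\le0$. Then its flat limit is a complete intersection. If $\beta=0$, no plane contains a part of $Z_1$ of degree greater than three.
\end{lemma}

\begin{proof}
Let $a$ be the degree of the part of $Z_1$ in the plane $x_0=0$. For $v=(0,1,1,1)$ we have $e_v\ge6+a$. So $a\le3+\beta/2$, provided that $\beta=0$ or that $x_0$ divides $Q$.

Choose a cubic equation over $R$ whose reduction $F$ is not divisible by $Q$. If $Q$ is irreducible, we are done. Otherwise the bound shows that $\beta=0$ and that $Q$ consists of two distinct planes. Each contains a part of $Z_1$ of degree three, and their common line is not a component. If $F$ vanished on one plane, the part in the other plane would have degree at most two. So $Q$ and $F$ are coprime.
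\end{proof}

For $t=3$ we use the stack introduced in characteristic zero in \cite{ADLW}. Let $\mathcal C$ consist of the smoothable Gorenstein curves with $h^0(\cO)=1$, whose dualizing sheaf is ample and globally generated, and whose canonical cycle is Chow semistable. It contains all double covers.

\begin{lemma}\label{L:chow}
Every curve of $\mathcal C$ is a complete intersection or a double cover.
\end{lemma}

\begin{proof}
Let $X$ be a smoothing with nonhyperelliptic generic fibre. By Lemma~\ref{L:ci}, its canonical image $X'$ is a family of complete intersections. The map $X\to X'$ is finite and birational, and both dualizing sheaves are isomorphic to $\cO(1)$. So the conductor is $\pi^j\cO_X$ for some $j\ge0$. If $j=0$, then $X=X'$.

Otherwise the map is not an isomorphism at any generic point of the special fibre, so all components of $Z_1$ are multiple. As $Z_1$ is connected, the bound on plane parts forces $Z_1=2\Gamma$ for a twisted cubic $\Gamma$. Over the generic point of $\Gamma$, the ring $\cO_{X_0}$ has length two. By Nakayama's lemma the image of $\cO_{X'}$ in it is proper, and hence has length one. Since $X_0$ is Cohen--Macaulay, it maps to $\Gamma$, and it is a double cover.
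\end{proof}

\begin{proposition}\label{P:three}
The value $t=3$ is good, and $\cU(3)=\mathcal C$.
\end{proposition}

\begin{proof}
Where $\omega$ is globally generated, the invariants $s$ of the canonical Chow form are sections of multiples of $L_3=\kappa-3\lambda$. The other curves of $\cU$ have a separating node \cite[Theorem~3.3]{CFHR}, so they lie in the closure of $\Delta_1\cup\Delta_2$. The Chow form evaluated on $a,b\in V$ is the norm of $b$ along the divisor of $a$. At a general point of $\Delta_1$ or $\Delta_2$, this norm is regular and vanishes. So the sections $s$ extend to $\cU$, and $\bigcup\cU_s=\mathcal C$.

Let $P'\to\mathcal C$ be the $GL_4$-torsor of bases $x_0,\dots,x_3$ of $V$. Let $S$ be the closure of its image among the semistable Chow forms. We claim that $P'\to S$ is adequately affine. This can be checked \'etale locally near a closed point $[Z_1]$. So we may assume that $S$ is affine, and that $x_0,x_1$ have no common zero on the cycles of $S$.

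The canonical ring $A$ of a curve in $P'$ is free over the polynomial ring in $x_0,x_1$. The quotient $A/(x_0,x_1)$ is Gorenstein, with Hilbert function $(1,2,2,1)$ and socle identified with $H^1(\omega)$. The lifts $y_2,y_3\in A_2$ of the basis dual to $x_2,x_3$ form a torsor $\widetilde P\to P'$ under $H^{\oplus2}$, where $H=x_0V+x_1V$ has rank seven. The structure constants of $A$ in the basis $1,x_2,x_3,y_2,y_3,x_2y_2$ determine the curve and all these data. Graded algebras with such a basis and with cycle in $S$ are parametrized by an affine scheme. In this scheme $\widetilde P$ is open by Lemma~\ref{L:U}, and closed because smoothability is a closed condition. So $\widetilde P$ is affine.

No nonzero element of $H$ vanishes on the support of $Z_1$. For if $x_0a+x_1b$ does, then $b/x_0=-a/x_1$ is a regular function on a reduced connected curve. It is constant, and since the curve is nondegenerate, $x_0a+x_1b=0$. So there are seven points $p_1,\dots,p_7$ of $Z_1$ that impose independent conditions on $H$.

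Cut the universal curve by the member of the pencil $\langle x_0,x_1\rangle$ through $p_j$. After \'etale localization on $S$, this divisor has an open and closed part $D_j$ specializing to $p_j$. It is finite, flat and surjective over $P'$. After shrinking $S$, any choice of one point in each $D_j$ imposes independent conditions on $H$. So over
\[
\Sigma=D_1\times_{P'}\dots\times_{P'}D_7
\]
there are unique lifts $y_2,y_3$ vanishing at the seven points. Hence $\Sigma$ is closed in $\Sigma\times_{P'}\widetilde P$, which is finite over $\widetilde P$. Thus $P'$ has a finite flat cover by an affine scheme. It therefore has an affine coarse moduli space, which is adequate \cite{Alp}. This proves the claim.

As $GL_4$ is reductive, $\mathcal C$ has an adequate moduli space that is affine and of finite type over the Chow quotient. It is proper by semistable reduction and Lemma~\ref{L:ci}. So it is finite over the Chow quotient.
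\end{proof}

\subsection{Proof of Theorem~\ref{T:GIT}}

For $t=3$, apply Proposition~\ref{P:three} and Lemma~\ref{L:chow}.

Let $t\ne3$. Invariants give sections of multiples of $L_t$, so the curves of $P^{ss}$ lie in $\cU(t)$. For $t\ge2$ they have no nodally attached elliptic tail, by degeneration (a) of \S\ref{S:unstable}. So $\omega^N$ is very ample on them. Hence $P^{ss}$ is a separated scheme: it is a locally closed subscheme of a Hilbert scheme, or a $PGL_4$-torsor over one.

By Propositions~\ref{P:N} and~\ref{P:key} and Lemma~\ref{L:ci}, every semistable limit of general points of $P^{ss}$ comes from a family in $\cD$ if $t<3$, and from a family in $\cI$ if $t>3$. This is the valuative criterion for $P^{ss}\to\mathbf P^{ss}$, which it suffices to check on a dense open subset. So this morphism is proper. As $P^{ss}$ is separated, all its curves lie in $\cD$, respectively $\cI$.

The fibres are finite. For $t<3$ the embedded curve is the reduced cycle $Z$, and a differential is determined by its square up to a sign on each component. For $t>3$, the map $\mu$ determines the frame of $V$ and the irreducible quadric, and the curve is the divisor on this normal surface with the given cycle.

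So $P^{ss}\to\mathbf P^{ss}$ is finite. The adequate moduli space of $[P^{ss}/G]$ is then finite over the projective scheme $\mathbf P^{ss}/\!\!/G$. Hence $t$ is good, and $\cU(t)=[P^{ss}/G]$ by Lemma~\ref{L:good}. The criterion \eqref{E:HM3} was obtained in \S\ref{S:neg}.\qed

\end{document}
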